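# Infinite-dimensional invariant tori near circular and annular vortex patches

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct vortex patch solutions of the planar Euler equations that have infinitely many rationally independent frequencies. They have analytic boundaries and fill invariant tori homeomorphic to $\mathbb T^{\mathbb N}$, arbitrarily close to the disc and to almost every annulus. We also remove the symmetry and normal ellipticity assumptions from the theorem of Hassainia, Hmidi and Roulley on finite-dimensional tori near annuli.

## 1. Results

A vortex patch is a Yudovich solution with vorticity $\mathbf 1_{D_t}$. The unit disc and the annuli $A_b=\{b<|z|<1\}$ are stationary. The linear frequencies of the $j$-th boundary mode of $A_b$ are the eigenvalues $\frac12(j\lambda\pm\vartheta_j)$ of
$$M_j=\frac12\begin{pmatrix}2j\lambda-1&b^j\\-b^j&1\end{pmatrix},\qquad \lambda=\frac{1-b^2}2,\qquad \vartheta_j=\sqrt{(j\lambda-1)^2-b^{2j}}.$$
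The matrix $M_2$ is never diagonalizable. A mode $j\ge3$ is elliptic if $j\lambda-1>b^j$ and hyperbolic if $j\lambda-1<b^j$.

**Known results.** Hassainia, Hmidi and Roulley [1, Theorem 1.1] construct quasi-periodic patches of Sobolev regularity near $A_b$, for $b$ in a set of asymptotically full measure. They assume $m$-fold symmetry, with $m\ge3$ so large that all remaining modes are elliptic. They suggest that hyperbolic normal modes could be allowed.

Quasi-periodic patches are also known near Kirchhoff ellipses [2] and in a circular container [3]; see [4] for a 2026 account. All these tori are finite-dimensional.

Infinite-dimensional tori for a non-integrable equation without external parameters were obtained for NLS by Bernier, Grébert and Robert [5]. Later results treat resonant NLS [6], perturbed mKdV [7] and generalized Benjamin–Ono equations [8]. For Euler on tori there are explicit almost periodic solutions that involve no small divisors [9]. To my knowledge, no vortex patch near a disc or an annulus with infinitely many frequencies was known.

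Put $b_1=1$ and $b_2=b$. The index $k$ labels the boundary curves.

**Theorem 1.** Consider the unit disc, or $A_b$ with $b$ in a certain subset of $(0,1)$ of full measure. For every $\delta>0$ and $m\ge1$ there are $\sigma>0$, a rationally independent sequence $\omega\in\mathbb R^{\mathbb N}$, and $m$-fold symmetric domains $D(\varphi)$, $\varphi\in\mathbb T^{\mathbb N}$, with the following properties.

1. The boundary curves $\alpha\mapsto Z_k(\varphi,\alpha)$ are holomorphic in $|\operatorname{Im}\alpha|<\sigma$, are $\delta$-close there to $b_ke^{i\alpha}$ in $C^1$, and enclose exactly the areas $\pi b_k^2$.
2. For every $\varphi$, the function $t\mapsto\mathbf 1_{D(\varphi-\omega t)}$ solves the Euler equations.
3. The map $\varphi\mapsto\mathbf 1_{D(\varphi)}$ is a topological embedding of $\mathbb T^{\mathbb N}$ into $L^1(\mathbb R^2)$.

These solutions are almost periodic and not quasi-periodic.

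The excited modes in Theorem 1 are sparse, and their amplitudes decay very fast. For finitely many frequencies, the modes and amplitudes can be prescribed.

**Theorem 2.** Let $\mathbf j=(j_1,\dots,j_d)$ consist of distinct integers $j_i\ge3$ that are elliptic for all $b$ in a compact interval $I\subset(0,1)$. Choose an eigenvalue branch $\omega_i^\circ(b)$ of each $M_{j_i}$, with a real-analytic eigenvector $v_i(b)$. Fix $\Omega\in\mathbb R$.

There is $\varkappa>0$ such that, for every sufficiently small $a\in(0,\infty)^d$ and all $b\in I$ outside a set of measure $O(|a|^\varkappa)$, there is a vortex patch with boundaries
$$\theta\mapsto\sqrt{b_k^2+2r_k(\mathbf j\theta-\omega t)}\;e^{i\theta},\qquad k=1,2.$$
Here $\omega=\omega^\circ+O(|a|^{1/2})$, and $\omega+\Omega\mathbf j$ is rationally independent. The function $r:\mathbb T^d\to\mathbb R^2$ is even and analytic, and in a fixed complex strip
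$$r(\varphi)=\sum_i a_iv_i\cos\varphi_i+O(|a|^{3/2}).$$

In the rotating frame of [1] the frequency vector is $\omega+\Omega\mathbf j$. Taking all $j_i\in m\mathbb N$ therefore recovers the theorem of [1]. Theorem 2 needs no rotational symmetry and no condition on $\Omega$. It allows hyperbolic and Jordan normal modes, and it gives analytic solutions.

**Method.** We use a parametrization method in the spirit of [10], with the traveling ansatz of [11]. In Lagrangian variables, the linearized normal equation has constant coefficients up to an analytic kernel. We then add one mode at a time, as in Pöschel [12] and in [5].

The main obstacle is that the frequency of a high mode $J$ is $c_1J-\frac12$ up to an exponentially small error. High modes are thus almost completely resonant. We absorb their resonances into finite blocks by Fourier shifts, as in [13], and prove that a new frequency has twist $-\kappa J^2+O(J\log J)$. The coefficient $\kappa$ is explicit and stays negative along the induction. The related cubic effect for flat interfaces was studied in [14].

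## 2. The equation and its linearization

Let $N=1$ for the disc and $N=2$ for the annulus. Let $1\le k,l\le N$ and $\Gamma_k=(-1)^{k+1}$. The parameter $b$ lies in a fixed compact interval $I_*\subset(0,1)$. For the disc, $b$ is a dummy parameter that does not enter the equations.

A prime denotes the derivative along a curve. Integrals over tori are normalized, $\langle\cdot\rangle$ is the mean in all angles, and $\langle\cdot\rangle_\alpha$ is the mean in $\alpha$. Put $[A,B]=\operatorname{Im}(\bar AB)$.

Fix $d\ge0$ and $\mathbf j\in\mathbb Z^d$. We seek curves
$$Z_k(\varphi,\alpha)=e^{i\alpha}W_k(\varphi+\mathbf j\alpha)$$
near $Z_k^\circ=b_ke^{i\alpha}$, where $W_k$ has real Fourier coefficients. Write $\Delta Z=Z_k(\varphi,\alpha)-Z_l(\varphi,\beta)$. The contour dynamics formula [15, Chapter 8] and an integration by parts give the boundary velocity
$$u_k=-\sum_l\Gamma_l\int\log|\Delta Z|\,Z_l'(\beta)\,d\beta=\sum_l\frac{\Gamma_l}2\int\frac{\Delta Z}{\overline{\Delta Z}}\,\overline{Z_l'(\beta)}\,d\beta .$$
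For $\omega\in\mathbb R^d$ and $c\in\mathbb R^N$ set
$$\mathcal D_k=-\omega\cdot\partial_\varphi+c_k\partial_\alpha,\qquad F_k=\mathcal D_kZ_k-u_k,\qquad G_k=\tfrac12\langle[Z_k,Z_k']\rangle_\alpha-\tfrac12b_k^2 .$$
If $F=G=0$, the curves $Z_k(\varphi-\omega t,\alpha+c_kt)$ move with the fluid. They then bound a vortex patch solution with the required areas. The curves $Z^\circ$ solve these equations with $c=(\lambda,0)$ for the annulus and $c=\frac12$ for the disc.

Put $g=|Z'|^{-2}$. Write a vector field along $Z$ as $Y=(\tau-ig\rho)Z'$. We call $\tau$ its tangential component and $\rho=[Y,Z']$ its normal component. Define
$$(\mathcal L\rho)_k=\mathcal D_k\rho_k+\partial_\alpha\sum_l\Gamma_l\int\log|\Delta Z|\,\rho_l(\beta)\,d\beta,$$
$$(\mathcal K\rho)_k=g_k\sum_l\Gamma_l\int(\partial_\alpha\arg\Delta Z)\,\rho_l(\beta)\,d\beta,\qquad s=g\left(\tfrac12-2\mathcal D\arg Z'\right).$$
The kernel of $\mathcal K$ extends smoothly to the diagonal.

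**Lemma 3.** With $d$ denoting the differential in $Z$,
$$\langle[F,Z']\rangle_\alpha=\mathcal DG,\qquad dG(Y)=\langle\rho\rangle_\alpha, \tag{1}$$
$$[dF(Y),Z']=\mathcal L\rho-[Y,F'],\qquad dF(\tau Z')=(\mathcal D\tau)Z'+\tau F'. \tag{2}$$
Modulo terms linear in $F'$, the tangential component of $dF(Y)$ is
$$\mathcal D\tau-s\rho-\mathcal K\rho. \tag{3}$$

*Proof.* The second identity in (1) is an integration by parts. The first follows from it, because $u$ has zero flux through each curve. The second identity in (2) expresses invariance under reparametrization.

Differentiating the formula for $u$ and integrating by parts gives
$$du(Y)_k=i\sum_l\Gamma_l\int\frac{[Z_l'(\beta),\Delta Y]}{\overline{\Delta Z}}\,d\beta=\mathcal A_kY_k+i\sum_l\Gamma_l\,\mathrm{pv}\!\!\int\frac{\rho_l(\beta)}{\overline{\Delta Z}}\,d\beta ,$$
where $\mathcal A_k$ acts pointwise. Its complex-linear part is $\frac i2\sum_l\Gamma_l\,\mathrm{wind}_l$. Here $\mathrm{wind}_l$ is the winding number of $Z_l$ around $Z_k(\alpha)$, counted as $\frac12$ if $l=k$. Hence $\mathcal AY=\frac i4Y+B\bar Y$ for some function $B$, and
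$$[\mathcal AY,Z']+[Y,\mathcal AZ']=0 .$$
Taking $Y=Z'$ shows that $\mathcal AZ'=u'=\mathcal DZ'-F'$, which determines $B$.

The principal value term has normal component $\mathcal D\rho-\mathcal L\rho$ and tangential component $\mathcal K\rho$. Expanding $\mathcal D[Y,Z']$ now gives the first identity in (2).

Finally, let $Y_0=-i/\overline{Z'}$. Modulo $F'$,
$$\frac{\mathcal AY_0-\mathcal DY_0}{Z'}=g\left(\tfrac12+i\mathcal D\log Z'-i\mathcal D\log\overline{Z'}\right)=s .$$
This proves (3). ∎

**Norms.** Fix weights $w_i\ge1$. They equal $1$ except in Section 5. For a function or kernel $f(\varphi,\alpha,\beta)$ put
$$\|f\|_\sigma=\sum|\hat f(\ell,j,j')|\,e^{\sigma(|\ell|+|j|+|j'|)}\prod_iw_i^{|\ell_i|}.$$
An integral operator in $\alpha$ is given the norm of its kernel. Products and compositions are submultiplicative. For curves we use $\|Z\|_\sigma^*=\|Z\|_\sigma+\|Z'\|_\sigma$.

For $\sigma\le\sigma_0(I_*)$ we have
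$$\|\Delta Z/\Delta Z^\circ-1\|_\sigma\le C\|Z-Z^\circ\|_\sigma^* .$$
For $k=l$, this holds because $(e^{ij\alpha}-e^{ij\beta})/(e^{i\alpha}-e^{i\beta})$ is a sum of $|j|$ monomials of degree at most $|j|+1$. For $k\ne l$, expand $1/\Delta Z^\circ$ in a geometric series.

Consequently $u$ and $\log|\Delta Z/\Delta Z^\circ|$ are bounded holomorphic functions of $b$ and of the Fourier coefficients of $Z$, on a ball $\|Z-Z^\circ\|_\sigma^*<2\delta_0$. For complex coefficients, $\bar Z$ means $Z(-\varphi,-\alpha)$, and Lemma 3 persists by analytic continuation. The radius and the bounds do not depend on $d,\mathbf j,w$. We call $Z$ *small* if $\|Z-Z^\circ\|_\sigma^*<\delta_0$.

On functions with zero $\alpha$-mean, index the modes by $\iota=(j,k)$ with $j\ne0$, and put $-\iota=(-j,k)$. On these functions $\mathcal L=i(L^\flat+R)$. The operator $R$ has an analytic kernel, and $L^\flat$ is diagonal with symbol
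$$-\omega\cdot\ell+c_kj-\tfrac12\Gamma_k\operatorname{sgn}j .$$

**Symmetries.** All scalar functions depend only on $\varphi+\mathbf j\alpha$. Variations of $Z$ have even $\rho$ and odd $\tau$, and the components of $F$ have the opposite parities.

Accordingly, the matrix entries $V_{\iota\iota'}(\ell)$ of our operators vanish unless $j-j'=\mathbf j\cdot\ell$. We call $V$ even or odd if its entries are real and $V_{-\iota,-\iota'}(-\ell)=\pm V_{\iota\iota'}(\ell)$. Both $L^\flat$ and $R$ are odd. All constructions below preserve these symmetries, with reality required only for real $b$.

## 3. Normal forms and divisors

A *block structure* consists of an odd, finitely supported map $\iota\mapsto\mathbf p(\iota)\in\mathbb Z^d$ and an integer $j_0\ge0$. The *level* of $\iota$ is $\pi(\iota)=j-\mathbf j\cdot\mathbf p(\iota)$. We require $|\pi|\le j_0$ on the support of $\mathbf p$.

The *low blocks* are the nonempty level sets with $|\pi|\le j_0$. Every other index forms a *high block* by itself.

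A *normal form* is an operator $\mathcal N=L^\flat+S$, where $S$ is odd, has an analytic kernel, and has only entries $S_{\iota\iota'}(\mathbf p(\iota)-\mathbf p(\iota'))$ with $\iota,\iota'$ in the same block. We identify $\mathcal N$ with $(\omega,c,S)$. For a block $B$ put
$$(M_B)_{\iota\iota'}=\left(c_kj-\tfrac12\Gamma_k\operatorname{sgn}j-\omega\cdot\mathbf p(\iota)\right)\delta_{\iota\iota'}+S_{\iota\iota'}(\mathbf p(\iota)-\mathbf p(\iota')).$$

Functions and operators split into invariant *cells* of bounded dimension.

- **Type 0**, labelled $(\ell,k)$. This is the mode $e^{i\ell\cdot(\varphi+\mathbf j\alpha)}$ on curve $k$. On it, $-i\mathcal D_k$ acts as $(c_k\mathbf j-\omega)\cdot\ell$.
- **Type 1**, labelled $(\ell,B)$ with $\pi(B)=\mathbf j\cdot\ell$. It is spanned by the functions $e^{i((\ell+\mathbf p(\iota))\cdot\varphi+j\alpha)}\mathbf e_k$, $\iota\in B$. On it, $\mathcal N$ acts as $M_B-\omega\cdot\ell$.
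- **Type 2**, labelled $(\ell,B,B')$ with $\pi(B)-\pi(B')=\mathbf j\cdot\ell$. It consists of the entries $V_{\iota\iota'}(\ell+\mathbf p(\iota)-\mathbf p(\iota'))$ with $\iota\in B$, $\iota'\in B'$. On it, $\operatorname{ad}\mathcal N$ acts as $V\mapsto M_BV-VM_{B'}-(\omega\cdot\ell)V$.

The *resonant* cells are those of types 0 and 1 with $\ell=0$, and the cells $(0,B,B)$. The resonant cell of type 1, which may be zero, is the *central cell*.

The *divisor* $d_{\mathfrak c}$ of a nonresonant cell $\mathfrak c$ is the determinant of the action just described. The size $|\mathfrak c|$ is $1+|\ell|$ plus the absolute levels of its blocks. Then $\sum|\mathfrak c|^{-d-2}<\infty$. Our Diophantine condition is
$$|d_{\mathfrak c}|\ge\gamma|\mathfrak c|^{-\nu}\quad\text{for all nonresonant }\mathfrak c. \tag{4}$$

Put $\tilde\omega=\omega-c_1\mathbf j$ and $\xi=(\tilde\omega,c_1-c_2)$, omitting the last entry if $N=1$. Every divisor has the form
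$$d_{\mathfrak c}=\det(\xi\cdot\mathbf n+E),\qquad \mathbf n=-(\ell,n_*). \tag{5}$$
Here $n_*=(k-1)\,\mathbf j\cdot\ell$ for type 0, $n_*=j_B$ for type 1, and $n_*=j_B-j_{B'}$ for type 2. We have put $j_B=j$ for a high block $B=\{(j,2)\}$, and $j_B=0$ otherwise. If $\mathcal N$ is smooth in $b$, the matrices $E$ are bounded in each $C^r$, uniformly in the cell.

A smooth vector function is *nondegenerate* at $b$ if the Taylor series of its components at $b$ are linearly independent. A function is *flat* at $b$ if its Taylor series vanishes.

**Lemma 4.** Let $\xi$ be nondegenerate on a compact interval $I$, and fix a bound for the order of the real matrices $E$. There are $q,\delta,C$ with the following property. Let $I'\subset I$ be an interval and $\mathbf n\ne0$ an integer vector, and suppose
$$\|\xi^*-\xi\|_{C^{q+1}(I')}\le\delta,\qquad\|E\|_{C^{q+1}(I')}\le\delta|\mathbf n| .$$
Then $|\{b\in I':|\det(\xi^*\cdot\mathbf n+E)|\le\eta\}|\le C\eta^{1/q}$.

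We call such determinants *transversal*.

*Proof.* We use the standard sublevel estimate [16, Theorem 17.1]. If $f$ is defined on an interval of length at most one, with $\|f\|_{C^{q+1}}\le C_1$ and $\max_{0\le i\le q}|f^{(i)}|\ge C_1^{-1}$ everywhere, then $|\{|f|\le\eta\}|\le C(q,C_1)\eta^{1/q}$.

Let $p$ be the order of $E$. For a unit vector $v$, the function $(\xi\cdot v)^p$ is nowhere flat. By compactness, these functions satisfy the hypotheses above uniformly. So does their small perturbation $|\mathbf n|^{-p}\det(\xi^*\cdot\mathbf n+E)$. ∎

**Lemma 5.** Let $\mathcal N$ be smooth on $I$, with $\xi$ nondegenerate on $I$.

(a) There is $\nu$ such that, for almost every $b$, all but finitely many divisors satisfy $|d_{\mathfrak c}(b)|\ge|\mathfrak c|^{-\nu}$.

(b) Suppose no divisor is flat at $b_0$. Then there are a neighbourhood $I_0$ of $b_0$ and constants $q,\nu,C$ with the following property. For any normal form on an interval $I'\subset I_0$ that is sufficiently $C^{q+1}$-close to $\mathcal N$, condition (4) fails on a set of measure at most $C\gamma^{1/q}$. The required closeness does not depend on $I'$ or $\gamma$.

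*Proof.* Divisors with large $|\mathbf n|$ are transversal. Consider the cells with bounded $\mathbf n$. All but finitely many of them have type 2 and join high blocks $\{(j,k)\}$ and $\{(j',k)\}$, with $j,j'$ large and of the same sign. For these cells $\ell\ne0$, and $E=S_{\iota\iota}(0)-S_{\iota'\iota'}(0)$ tends to zero in $C^\infty$.

Thus all but finitely many divisors are transversal, and they remain so under small perturbations. Borel–Cantelli gives (a). For (b), apply the sublevel estimate near $b_0$ to the finitely many remaining divisors, and sum over all cells with $\nu\ge q(d+2)$. ∎

## 4. A KAM theorem

Consider data $X=(Z,\omega,c,U,S)$, where $U$ is even and invertible and $U-1$ has an analytic kernel. The errors are $F$, $G$ and
$$P=U^{-1}(L^\flat+R)U-\mathcal N .$$
Let $\rho^\varphi=[\partial_\varphi Z,Z']$, and let $\Pi_0$ be the projection onto the central cell. The operator $U^{-1}$ is always applied to the part of a function with zero $\alpha$-mean. For a scale $\varepsilon\in(0,1]$ define
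$$T(y,\varpi)=i\mathcal Ny-\varepsilon^{-1}\Pi_0U^{-1}(\varpi\cdot\rho^\varphi).$$
It maps an even function $y$ in the central cell and a vector $\varpi\in\mathbb R^d$ to an odd function in the central cell.

**Proposition 6.** Fix $\mathbf j$, a block structure, $0<\sigma'<\sigma\le\sigma_0$, $\nu$ and $r$. There is $A_0$ such that the following holds for each $A\ge A_0$ and all sufficiently small $\gamma$, uniformly in $w$, $\varepsilon$ and the compact interval $I\subset I_*$.

Let $X$ be holomorphic on the complex $\gamma$-neighbourhood of $I$. Suppose that, on this neighbourhood and in the $\sigma$-norms:

- $Z$ is small;
- $\omega$, $c$, $S$, $U^{\pm1}-1$, $\varepsilon^{-1}\partial_\varphi Z$ and a holomorphic right inverse of $T$ are bounded by $\gamma^{-1}$;
- $\|F\|+\|G\|\le\varepsilon\gamma^A$ and $\|P\|\le\gamma^A$.

Then there is a $C^\infty$ map $X^\infty$ on $I$ such that, in the $\sigma'$-norms,
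$$\|X^\infty-X\|_{C^r(I)}\le\gamma^{A/2},\qquad\|Z^\infty-Z\|^*\le\varepsilon\gamma^{A/2}.$$
At every $b$ where the normal form of $X^\infty$ satisfies (4), we have $F=G=P=0$, and $T$ is onto.

*Proof.* Put $\Lambda_n=2^n/\gamma$ and $\eta_n=\gamma^{A(3/2)^n}$. At step $n$, write $f\preceq\eta$ if $\|f\|\le\Lambda_n^C\eta$ with $C$ independent of $n,A,\gamma$.

Step $n$ decreases the analyticity width a bounded number of times, each time by a small fixed multiple of $2^{-n}$. A derivative therefore costs a factor $\preceq1$. Let $\Pi$ be the projection onto the cells of size at most $\Lambda_n^2$. Applying $1-\Pi$ gains a factor $C\exp(-2^{-n}\Lambda_n^2/C)\le\eta_n$.

We construct $X_n$, holomorphic on the complex $h_n$-neighbourhood of a compact set $K_n$, starting with $X_0=X$, $K_0=I$, $h_0=\gamma$. It satisfies the assumed bounds with $2\gamma^{-1}$ and $\eta_n$ in place of $\gamma^{-1}$ and $\gamma^A$. Moreover,
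$$X_{n+1}-X_n\preceq\eta_n,\qquad Z_{n+1}-Z_n\preceq\varepsilon\eta_n. \tag{6}$$

*Parameters.* Let $K_{n+1}$ be the subset of $K_n$ where the divisors of $X_n$ with $|\mathfrak c|\le\Lambda_n^2$ satisfy (4) with $\gamma/2$. By Cauchy's estimate and (6) for the earlier steps, the $b$-derivative of $(\omega,c,S)$ is $O(\gamma^{-2})$ on the $h_n/2$-neighbourhood of $K_n$.

Hence the same divisors satisfy (4) with $\gamma/4$ on the $h_{n+1}$-neighbourhood of $K_{n+1}$, where $h_{n+1}=\Lambda_n^{-C_0}$ for a fixed large $C_0$. Apply Cramer's rule in a basis normalized for the weighted norm. It shows that the inverses on these cells are $\preceq1$, uniformly in $w$.

*(a) Normal correction.* By (1), the function $f=\mathcal LG-[F,Z']$ has zero $\alpha$-mean. Solve
$$i\mathcal Ny-\Pi U^{-1}(\delta\omega\cdot\rho^\varphi)=\Pi U^{-1}f .$$
On the central cell, use the right inverse of $T$, with $\varpi=\varepsilon\,\delta\omega$. Then invert $\mathcal N$ on the other cells. This gives $y\preceq\varepsilon\eta_n$ and $\delta\omega\preceq\eta_n$. Put $\rho=Uy-G$, so that $G+\langle\rho\rangle_\alpha=0$.

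Consider the vector field
$$F+dF(-ig\rho Z')-\delta\omega\cdot\partial_\varphi Z. \tag{7}$$
By (2), its normal component consists of $iUPy$, $-\delta\omega\cdot\partial_\varphi G$, $[ig\rho Z',F']$ and truncation errors. Each of these is $\preceq\varepsilon\eta_n^2$.

*(b) Tangential correction.* Let $f_1\preceq\varepsilon\eta_n$ be the tangential component of (7). Solve $\mathcal D\tau+\delta c=-\Pi f_1$, with $\delta c$ absorbing the mean. Add $Y=(\tau-ig\rho)Z'$, $\delta\omega$ and $\delta c$ to $Z$, $\omega$ and $c$. By (2) and Taylor's formula, the new $F$ and $G$ are $\preceq\varepsilon\eta_n^2$.

*(c) Reduction.* With the new $Z,\omega,c$ and the old $U,S$, the third error is
$$P_1=P+U^{-1}\big(\operatorname{ad}(\delta L^\flat)(U-1)+\delta R\,U\big)\preceq\eta_n .$$
Add its resonant part $P_1^{\rm res}$ to $S$. Solve $(\operatorname{ad}\mathcal N)V=-\Pi(P_1-P_1^{\rm res})$ with the old $\mathcal N$, and replace $U$ by $U(1+V)$. Then $V\preceq\eta_n$, and the new error is
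$$(1+V)^{-1}\Big((1-\Pi)(P_1-P_1^{\rm res})+\operatorname{ad}(\delta L^\flat)V+P_1V-VP_1^{\rm res}\Big)\preceq\eta_n^2 .$$

The map $T$ changes by $\preceq\eta_n$, so its right inverse persists by a Neumann series. For large $A$ we have $\Lambda_n^C\eta_n^2\le\eta_{n+1}$ for all $n$. This closes the induction.

*Limit.* Let $\chi_n$ be a smooth cutoff equal to $1$ on $K_{n+1}$ and supported in its real $h_{n+1}/2$-neighbourhood, with $|\partial_b^p\chi_n|\le C_ph_{n+1}^{-p}$. Put
$$X^\infty=X+\sum_n\chi_n(X_{n+1}-X_n).$$
The $n$-th term has $C^p$-norm at most $C_p\Lambda_n^{C(p+1)}\eta_n$. This proves smoothness and the stated estimates.

On $K_n$ we have $X^\infty-X_n\preceq\eta_n$. So if $X^\infty(b)$ satisfies (4), induction shows that $b\in K_n$ for every $n$. At such a point $X^\infty=\lim X_n$, and the last assertion follows. ∎

## 5. Proof of Theorem 2

Put $\mathbf p(\pm j_i,k)=\pm e_i$ for both values of $k$, and $\mathbf p=0$ elsewhere. At $Z^\circ$, the operator $L^\flat+R$ equals $i\omega\cdot\partial_\varphi+\operatorname{sgn}(j)M_{|j|}$ on mode $j$.

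Take $j_0$ large. For $|j|>j_0$, diagonalize $M_{|j|}$ by a holomorphic matrix $1+O(|b|^{|j|})$. Leave the other modes unchanged. This defines $U$ and $S$ with $P=0$ at $Z^\circ$. We take $\omega=\omega^\circ$ and $c=(\lambda,0)$.

**No divisor vanishes identically.** We have $\vartheta_1=\lambda$ and $\vartheta_2=0$. Under analytic continuation to $b\to\infty$, we have $|\vartheta_j|\sim|b|^j$ for $j\ge3$. Hence $1,\lambda,\vartheta_3,\vartheta_4,\dots$ are linearly independent. In particular, $\xi$ and $\omega^\circ+\Omega\mathbf j$ are nondegenerate, and no divisor of type 0 vanishes identically.

In the other divisors the terms $j\lambda/2$ cancel. Up to constants, a divisor of type 1 is a product of factors
$$\sum_i\pm\ell_i^*\vartheta_{j_i}\pm\vartheta_{|j|},\qquad \ell^*=\ell+\mathbf p(j),\quad j=\mathbf j\cdot\ell^*\ne0 .$$
If a factor vanishes identically, then $\ell^*=\pm e_i$ for some $i$. It follows that $\ell^*=\mathbf p(j)$, so the cell is central.

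For type 2 the factors are
$$\sum_i\pm\ell_i^*\vartheta_{j_i}\pm\vartheta_{|j|}\pm\vartheta_{|j'|},\qquad\ell^*=\ell+\mathbf p(j)-\mathbf p(j'),\quad j-j'=\mathbf j\cdot\ell^* .$$
Identical vanishing forces $\ell^*=\varsigma\mathbf p(j)-\varsigma'\mathbf p(j')$ for some signs $\varsigma,\varsigma'$. Call the modes $\pm j_i$ excited. There are three cases.

- Neither $j$ nor $j'$ is excited. Then $\ell=0$ and $j=j'$. Either the cell is resonant, or its divisor is $\pm\vartheta_{|j|}\ne0$ with $|j|>j_0$.
- Exactly one is excited, say $j$. Then $\vartheta_{|j'|}\equiv0$, so $|j'|=2$. But $j'=(1-\varsigma)j\in\{0,2j\}$, which is impossible because $|j|\ge3$.
- Both are excited. Then $(1-\varsigma)j=(1-\varsigma')j'$, which gives $\ell=0$. Both modes have level zero, so the cell is resonant.

The divisors are analytic in $b$, so none is flat anywhere. Lemma 5(b) therefore applies on finitely many intervals covering $I$.

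**The approximate solution.** Ellipticity gives $0<\vartheta_{j_i}<j_i\lambda$, so $\omega_i^\circ\ne c_kj_i$. By (2) and (3), the equation $dF(Y_i)=0$ at $Z^\circ$ has a solution with normal component $v_i\cos(\varphi_i+j_i\alpha)$. Take
$$Z=Z^\circ+\sum_i a_iY_i,\qquad\varepsilon=|a|,\qquad w_i=\varepsilon/a_i .$$
Uniformly in the ratios of the $a_i$, we have $Z-Z^\circ=O(\varepsilon)$, $F,G=O(\varepsilon^2)$ and $P=O(\varepsilon)$.

In normalized bases, and up to signs and fixed constants, $T$ is an $O(\varepsilon)$ perturbation of the direct sum of the maps
$$(y_i,\varpi_i)\mapsto(M_{j_i}-\omega_i^\circ)y_i-\varpi_iv_i .$$
These maps have holomorphic right inverses, because $\omega_i^\circ$ is a simple eigenvalue.

Apply Proposition 6 with $r$ large and $\gamma=(C\varepsilon)^{1/A}$. By Lemma 5(b), we obtain solutions outside a set of measure $O(\gamma^{1/q})$. By Lemma 4, $\omega+\Omega\mathbf j$ is rationally independent outside a null set.

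To pass to polar coordinates, invert the odd analytic diffeomorphism $\varphi\mapsto\varphi+\mathbf j\arg W_k(\varphi)$, which is $O(\varepsilon)$-close to the identity. The first variation of $\frac12|Z_k|^2$ at $Z^\circ$ is $\rho_k$. This gives the stated expansion of $r$. ∎

## 6. Adding one frequency

From now on $w_i=\varepsilon=1$.

A *family* of dimension $d$ and width $\sigma$ consists of $\mathbf j$, a block structure, a compact interval $I\subset I_*$, a compact set $K\subset I$, and data $X(b)$ that are smooth on $I$ in the $\sigma$-norms. We require $Z$ to be small, and the following three conditions.

- **(F1)** The functions $(\xi,1)$ and $\omega$ are nondegenerate on $I$.
- **(F2)** On $K$ we have $F=G=P=0$, the map $T$ is onto, and no divisor vanishes.
- **(F3)** Write $s_1=\sum_\ell\mathsf s_\ell e^{i\ell\cdot(\varphi+\mathbf j\alpha)}$. On $K$, the following series has nonzero denominators and converges absolutely, and
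$$\kappa:=\sum_{\ell\in\mathbb Z^d}\frac{|\mathsf s_\ell|^2}{\tilde\omega\cdot\ell-\frac12}-\frac12\langle g_1^2\rangle<0 .$$

The stationary solution is a family of dimension $0$, with $K=I=I_*$. For the annulus, take $U,S$ as in Section 5. Then $\xi=\lambda$, and the only divisors are $\pm\vartheta_j$ with $j>j_0$. For the disc, take $U=1$ and $S=0$. In both cases the central cell is zero and $\kappa=-2\mathsf s_0^2-\frac12$.

**Proposition 7.** Let a family of dimension $d$ and width $\sigma$ be given, and let $\sigma'<\sigma$. For almost every $b_0\in K$ and every sufficiently large $J$, there is an integer $Q$ with the following property.

For all small $h>0$ there is a family $X^+$ of dimension $d+1$ and width $\sigma'$, with wave vector $(\mathbf j,J)$, on $I_h=[b_0+h,b_0+2h]$. Its compact set satisfies $|I_h\setminus K_h|=o(h)$. Uniformly on $I_h$,
$$Z^+(b)=Z(b)+(b-b_0)^Q\big(Z^{(1)}+o(1)\big),\qquad(\omega^+_1,\dots,\omega_d^+,c^+)=(\omega,c)(b)+o(1). \tag{8}$$
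The field $Z^{(1)}$ has a nonzero normal component, and it contains only the harmonics $\pm1$ in the new angle.

The proof occupies the rest of this section.

### 6.1. Choice of the base point

For large $J$, the block $\{(J,1)\}$ is high, and its matrix is the number
$$\mu_J=c_1J-\tfrac12+r_J .$$
Here $r_J$ is a diagonal entry of $S$, so it is exponentially small in every $C^r(I)$.

Add an angle $\psi$ with wave number $J$ and frequency $\mu_J$, and put $\Psi=\psi+J\alpha$. Keep $Z,U,S$ and the blocks unchanged. We call the result the *extended* normal form and write its Fourier indices as $(\ell,n)$. The word "harmonic" refers to $n$. The divisors with $n=0$ are the old ones.

Up to ordering, the new vector $\xi$ is $(\xi,-\frac12+r_J)$. As $J\to\infty$ it converges to $(\xi,-\frac12)$, which is nondegenerate by (F1). Apply Lemma 4 to this limit. We claim that the following functions are transversal, uniformly for $J\ge J_0$. In (i)–(iv) we assume $n\ne0$.

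(i) Divisors of type 0.

(ii) Divisors of type 1, except for $(\ell,n)=(0,\pm1)$ with $B=\{(\pm J,1)\}$.

(iii) Divisors of type 2 between two low blocks.

(iv) Divisors of type 2 between high blocks $\{\iota\}$ and $\{-\iota\}$, with $\iota\ne(\pm J,1)$.

(v) The functions $\tilde\omega\cdot\ell+n(r_J-\frac12)-\frac12$, with $(\ell,n)\ne(0,-1)$.

Case (i) is immediate. So is (v), once it is written as $\tilde\omega\cdot\ell+(n+1)(r_J-\frac12)-r_J$.

The matrices $E$ in (5) are bounded independently of $J$. So in (ii)–(iv) it suffices to consider $|\mathbf n|\le L$, with $L$ independent of $J$. Then $|\mathbf j\cdot\ell+nJ|\ge J/2$ for large $J$, and (iii) does not occur.

In (ii) and (iv) the block is $\{(j,k)\}$, with $j$ large and of the sign of $n$. Since $n_*$ is bounded, $k=1$. Up to an error that tends to zero in $C^\infty$, the divisors are respectively
$$-\tilde\omega\cdot\ell+\tfrac12(n-\operatorname{sgn}n),\qquad-\tilde\omega\cdot\ell+\tfrac12(n-2\operatorname{sgn}n).$$
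Outside the stated exceptions, these are nonzero integer combinations of the components of $(\xi,-\frac12)$. This proves the claim.

Almost every $b_0\in K$ has the following three properties, and we fix such a point.

- **(B1)** For all $J\ge J_0$, the functions (i)–(v) have absolute value at least $C^{-1}(J+|\ell|+|n|)^{-\nu}$ at $b_0$. This follows from the claim and Borel–Cantelli.
- **(B2)** The conclusion of Lemma 5(a) holds at $b_0$ for the old normal form. It also holds for every extended one with $J\ge J_0$, with respect to every block structure for which it is a normal form. There are only countably many such choices.
- **(B3)** The point $b_0$ is interior to $I$ and is not isolated in $K$. Each $r_J$ is either nonzero or flat at $b_0$. This excludes a countable set, because non-flat zeros are isolated.

By (B3), the Taylor series of $F,G,P$ vanish at $b_0$. By (F2) and (B2), the old normal form satisfies a condition (4) at $b_0$.

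### 6.2. Absorbing the resonances

We work at $b_0$, with $\omega^+=(\omega,\mu_J)$ and $\mathbf j^+=(\mathbf j,J)$. An *exponent* is a pair $(\mu,\pi(B))$, where $\mu$ is an eigenvalue of $M_B$.

Call two pairs *equivalent* if they differ by $(\omega^+\cdot\ell^+,\mathbf j^+\cdot\ell^+)$ for some $\ell^+\in\mathbb Z^{d+1}$. This vector determines $\ell^+$, since the divisors of type 0 are nonzero. A divisor of type 2 vanishes exactly when two exponents of its blocks are equivalent through its index $\ell^+$. For type 1, the second exponent is replaced by $(0,0)$.

From (F2), (B1) and (B2) we obtain four facts.

1. Equivalent exponents of low blocks are equal.
2. The only nonzero exponents equivalent to $(0,0)$ are those of $(\pm J,1)$.
3. No other high exponent is equivalent to its negative.
4. Only finitely many high blocks have an exponent equivalent to one of another block.

Choose a representative in each class. Take $(0,0)$ in its own class. In any other class take the low exponent if there is one, and a high exponent otherwise. By facts 1–3, opposite classes can be given opposite representatives.

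Keep $\mathbf p$ on the low blocks. For a high index $\iota$, let $\mathbf p(\iota)$ be the vector $\ell^+$ by which its exponent exceeds the representative. The new $\mathbf p$ is odd and finitely supported, and $\mathbf p(J,1)=e_{d+1}$. After increasing $j_0$, we obtain a block structure for which $\mathcal N$ is still a normal form.

For this structure, equivalent exponents are equal, and an exponent equivalent to $(0,0)$ equals $(0,0)$. So a divisor can vanish only if $\ell^+=0$. But a nonresonant cell with $\ell^+=0$ joins high blocks $\{(j,1)\}$ and $\{(j,2)\}$, and its divisor is an old one.

Hence no divisor of the new structure vanishes at $b_0$. By (B2), a condition (4) holds there.

### 6.3. A formal solution

Put $\rho^{(1)}=U(2\cos\Psi\,\mathbf e_1)$, so that $\mathcal L\rho^{(1)}=0$. Solve $\mathcal D\tau^{(1)}=(s+\mathcal K)\rho^{(1)}$ on the harmonics $\pm1$. Then
$$Z^{(1)}=(\tau^{(1)}-ig\rho^{(1)})Z'$$
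satisfies $dF(Z^{(1)})=dG(Z^{(1)})=0$.

At $b_0$, consider the linear system
$$dF(Y)-\delta\omega\cdot\partial_\varphi Z-\delta\mu\,\partial_\psi Z^{(1)}+\delta c\,Z'=E_1,\qquad dG(Y)=E_2. \tag{9}$$
Assume that $E_1,E_2$ have the symmetries of $F,G$, and that $\langle[E_1,Z']\rangle_\alpha=\mathcal DE_2$.

Then (9) is solvable with an arbitrarily small loss of width. Indeed, perform steps (a) and (b) of Proposition 6 without truncation, using the old blocks and treating each harmonic separately. Harmonic $0$ uses the old $T$ and determines $\delta\omega$ and $\delta c$. The unknown $\delta\mu$ covers the direction $\sin\Psi\,\mathbf e_1$, which is the exception in (ii). All other cells with $n\neq0$ are inverted using (B1).

Let $x=b-b_0$. We construct formal series $\hat Z,\hat\omega,\hat\mu,\hat c$ in $(x,a)$ that solve $F=G=0$, where $\hat\mu$ is the frequency of $\psi$. At $a=0$, take the Taylor series of $Z,\omega,c$. Take $Z^{(1)}$ as the coefficient of $x^0a$ in $\hat Z$, and $\mu_J(b_0)$ as the constant term of $\hat\mu$.

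Order the remaining monomials $x^pa^r$ by $r$ and then by $p$. The equation at order $x^pa^r$ has the form (9), where $\delta\mu$ is the coefficient of $x^pa^{r-1}$ in $\hat\mu$. Its compatibility condition follows from (1). So the series exist.

By induction, the coefficient of $a^r$ in $\hat Z$ contains only harmonics with $|n|\le r$ and $n\equiv r\pmod 2$. The series $\hat\omega,\hat\mu,\hat c$ are therefore even in $a$.

Finally, apply $U^{-1}$ to the normal equation at order $a$ and take the component along $e^{i\Psi}\mathbf e_1$. This shows that $\hat\mu(x,0)$ is the Taylor series of $\mu_J$.

### 6.4. The twist

Set $x=0$. A superscript $(r)$ denotes the coefficient of $a^r$, and a hat denotes an object built from the formal solution.

**Lemma 8.** The formal solution can be chosen so that, as $J\to\infty$,
$$\omega^{(2)}=O(1),\qquad c^{(2)}=O(J),\qquad\mu^{(2)}-Jc_1^{(2)}=-\kappa(b_0)J^2+O(J\log J).$$

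*Proof.* Call a function *slow* if it is independent of $\psi$ and bounded in $C^\infty$ uniformly in $J$. Call it *negligible* if it is $O(J^{-\infty})$ in $C^\infty$.

Our solution operators on harmonic $0$ do not depend on $J$, so they preserve slow functions. On the other harmonics they lose a fixed power of $J$ and finitely many derivatives, by (B1). So they preserve negligible functions.

*Step 1: first order.* A fixed smooth kernel sends $e^{i\Psi}$ to a negligible function. Also $\mathcal D_1e^{i\Psi}=i(\frac12-r_J)e^{i\Psi}$. Hence, up to negligible terms,
$$\rho^{(1)}=2\cos\Psi\,\mathbf e_1,\qquad\tau^{(1)}=2\operatorname{Re}(\tau_+e^{i\Psi})\,\mathbf e_1,\qquad\tau_+=\sum_\ell\frac{i\,\mathsf s_\ell\,e^{i\ell\cdot(\varphi+\mathbf j\alpha)}}{\tilde\omega\cdot\ell-\frac12}.$$
The last series is smooth, by (B1) for (v) with $n=0$ and $J=J_0$. Thus, up to negligible terms,
$$Z^{(1)}=(A_+e^{i\Psi}+A_-e^{-i\Psi})\,\mathbf e_1,$$
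with $A_\pm$ smooth and independent of $J$.

We claim that
$$\int\frac{\Delta Z^{(1)}}{\Delta Z}\,e^{\pm i\Psi(\beta)}\,d\beta\quad\text{is slow plus negligible.} \tag{10}$$
For $k\ne l$ this is clear, since $1/\Delta Z$ is smooth. For $k=l=2$ the kernel is negligible.

For $k=l=1$, the kernel $1/\Delta Z$ differs from $\cot\frac{\alpha-\beta}2\big/(2Z'(\alpha))$ by a smooth kernel. So for smooth $f$ and fixed $n\ne0$,
$$\mathrm{pv}\!\!\int\frac{f(\beta)e^{in\Psi(\beta)}}{\Delta Z}\,d\beta=-\frac{i\operatorname{sgn}n}{2Z'(\alpha)}\,f(\alpha)e^{in\Psi(\alpha)}+\text{negligible}.$$
For $n=0$ the integral is a fixed smooth function. It follows that the two contributions to harmonic $\pm2$ in (10) cancel, and that harmonic $0$ is slow. This proves (10).

*Step 2: second order, normal part.* Let $\hat\rho^a,\hat\rho^\psi,\hat\rho^\varphi$ be the normal components of $\partial_a\hat Z,\partial_\psi\hat Z,\partial_\varphi\hat Z$. By (1), they have zero $\alpha$-mean. Put
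$$\zeta=\tfrac12\big(\hat\rho^a-ia^{-1}\hat\rho^\psi\big),\qquad\text{so that}\quad\zeta^{(0)}=U(e^{i\Psi}\mathbf e_1).$$
Differentiate $\hat F=0$ in $a$ and in $\psi$, and use (2). This gives
$$\hat{\mathcal L}\zeta=a\big(\omega^{(2)}\cdot\hat\rho^\varphi+\mu^{(2)}\hat\rho^\psi\big)+O(a^3). \tag{11}$$
At order $a$ this reads
$$\mathcal L\zeta^{(1)}-\omega^{(2)}\cdot\rho^\varphi=-\mathcal L^{(1)}\zeta^{(0)} .$$
By (10), the right side is slow plus negligible. Hence the harmonics $\pm2$ of $\zeta^{(1)}$ are negligible.

The real part of the last equation is the normal part of (9) at order $a^2$, written for the unknown
$$\operatorname{Re}\zeta^{(1)}=[Z^{(2)},Z']+\tfrac12[Z^{(1)},\partial_\alpha Z^{(1)}].$$
On harmonic $0$, we choose its solution by applying the $J$-independent solution operator to this form of the equation. Then $\omega^{(2)}=O(1)$, and harmonic $0$ of $\operatorname{Re}\zeta^{(1)}$ is slow.

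Harmonic $0$ of $\operatorname{Im}\zeta^{(1)}$ equals harmonic $0$ of $-\frac12[\partial_\psi Z^{(1)},(\partial_\alpha-J\partial_\psi)Z^{(1)}]$, which is also slow. Thus $\zeta^{(1)}$ is slow plus negligible.

*Step 3: second order, tangential part.* Let $\tau^*$ be the coefficient of $a$ in the tangential component of $\partial_a\hat Z$. By (3),
$$\mathcal D\tau^*+2c^{(2)}=s^{(1)}\rho^{(1)}+\mathcal K^{(1)}\rho^{(1)}+2(s+\mathcal K)\operatorname{Re}\zeta^{(1)}+2\omega^{(2)}\cdot\operatorname{Re}\frac{\partial_\varphi Z}{Z'}. \tag{12}$$
By (10) and Step 2, the last three terms are slow plus negligible.

On the first curve, up to bounded multiples of $e^{\pm i\Psi}$ with slow coefficients, the first variations of $g$ and $\arg Z'$ are $-2g\,\partial_\alpha\tau^{(1)}$ and $-g\,\partial_\alpha\rho^{(1)}$. The formula for $s$ then shows that the coefficient of $e^{i\Psi}$ in $s_1^{(1)}$ is
$$2iJ\Big(-s_1\tau_++g_1\big(\mathcal D_1+\tfrac i2\big)g_1\Big)+\text{slow}.$$
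The mean of the leading term is $2J\kappa$. On the second curve $s^{(1)}$ is negligible. Averaging (12) therefore gives
$$c_1^{(2)}=2J\kappa+O(1),\qquad c_2^{(2)}=O(1). \tag{13}$$
Solving (12) also shows that harmonic $0$ of $\tau^*$ is $J$ times a slow function. The same then holds for harmonic $0$ of $Z^{(2)}$.

*Step 4: third order.* Take the coefficient of $a^2$ in (11), and apply the functional
$$f\mapsto\langle e^{-i\Psi}(U^{-1}f)_1\rangle .$$
It annihilates $\mathcal L\zeta^{(2)}$. The terms containing $\mu^{(2)}$ contribute exactly $-i\mu^{(2)}$ on the left and $i\mu^{(2)}$ on the right. All other terms are polynomially bounded in $J$, so in them we may drop $U^{-1}$. Up to negligible errors,
$$i\big(Jc_1^{(2)}-2\mu^{(2)}\big)=\Big\langle e^{-i\Psi}\Big(\omega^{(2)}\cdot(\hat\rho_1^\varphi)^{(1)}-(\mathcal L^{(1)}\zeta^{(1)})_1-\partial_\alpha\!\int He^{i\Psi(\beta)}d\beta\Big)\Big\rangle .$$
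Here $H$ is harmonic $0$ of the kernel
$$\operatorname{Re}\Big(\frac{\Delta Z^{(2)}}{\Delta Z}-\frac12\Big(\frac{\Delta Z^{(1)}}{\Delta Z}\Big)^2\Big),\qquad k=l=1 .$$

The first term on the right is $O(J)$. In the other two, integrating $\partial_\alpha$ by parts costs a factor $J$. Put $y=\alpha-\beta\in[-\pi,\pi]$. Since $\zeta^{(1)}$ is bounded and $|\Delta Z^{(1)}/\Delta Z|\le C\min(J,|y|^{-1})$, the second term is $O(J\log J)$.

The part of $H$ containing $Z^{(2)}$ is $J$ times a kernel bounded in $C^\infty$. Its contribution is negligible. The rest of $H$ is, up to negligible terms,
$$-\operatorname{Re}\frac{\Delta(A_+e^{i\Psi})\,\Delta(A_-e^{-i\Psi})}{(\Delta Z)^2}=f(\varphi,\alpha)\frac{\sin^2(Jy/2)}{\sin^2(y/2)}+O\big(\min(J,|y|^{-1})\big).$$
The quotient of sines is a trigonometric polynomial of degree $J-1$. It is therefore orthogonal to $e^{-iJy}$, and the third term is also $O(J\log J)$.

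We conclude that $2\mu^{(2)}=Jc_1^{(2)}+O(J\log J)$. Together with (13), this proves the lemma. ∎

### 6.5. The new frequencies are nondegenerate

Put $\Theta_J=\mu^{(2)}-Jc_1^{(2)}$. By (F3) and Lemma 8, $\Theta_J\ge J^2/C$ for large $J$. Substitute $a=x^Q$. With $\hat\xi$ denoting the components corresponding to the old $\xi$, we get
$$\hat\xi=\xi+\xi^{(2)}x^{2Q}+O(x^{2Q+1}),\qquad\hat\mu-J\hat c_1+\tfrac12=r_J+\Theta_Jx^{2Q}+O(x^{2Q+1}), \tag{14}$$
where $\xi^{(2)}=O(J)$. We show that (F1) holds for the new formal series, first choosing $J$ large and then $Q$ large. Fix $q_0$ such that the $q_0$-jets of $(\xi,1)$ at $b_0$ are independent.

If the Taylor series of $r_J$ is independent of those of $(\xi,1)$, then $(\hat\xi,\hat\mu-J\hat c_1,1)$ is nondegenerate for all large $Q$.

Otherwise $r_J=v_J\cdot(\xi,1)$ as Taylor series. Comparing $q_0$-jets shows that $v_J$ is exponentially small. By (14),
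$$\hat\mu-J\hat c_1+\tfrac12-v_J\cdot(\hat\xi,1)=(\Theta_J+o(1))x^{2Q}+O(x^{2Q+1}),$$
where $o(1)$ refers to $J\to\infty$. This series has order exactly $2Q$. If $2Q>q_0$, every nonzero combination of $(\hat\xi,1)$ has order at most $q_0$. So nondegeneracy holds in this case too.

Next let $V$ be the span of the $q_0$-jets of $\omega_1,\dots,\omega_d$. Suppose that the jet of $\mu_J$ lies in $V$ for infinitely many $J$. Then $V$ contains the jets of
$$c_1=\lim\mu_J/J\qquad\text{and}\qquad-\tfrac12=\lim(\mu_J-Jc_1).$$
It therefore contains the $d+1$ independent jets of $(\tilde\omega,1)$, although $\dim V\le d$. This is a contradiction. So $(\omega,\mu_J)$ is nondegenerate for large $J$, and $(\hat\omega,\hat\mu)$ is nondegenerate for large $Q$.

### 6.6. From the formal solution to a family

Fix a large $J$, and use the block structure of §6.2. Take $q,\nu$ large enough for Lemma 5(b) at $b_0$ and for the application of Lemma 4 in §6.1. Fix $Q>q+1$ as in §6.5.

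The Taylor series of $U$ and $S$ reduce $\hat{\mathcal L}$ up to an error $O(x^Q)$. Condition (4) holds at $b_0$. So step (c) of Proposition 6, applied at successive orders in $x$, gives formal series $\hat U,\hat S$ with $\hat P=0$. They agree with $U,S$ modulo $x^Q$.

The column of $T$ corresponding to $\psi$ is divisible by $x^Q$. We claim that after this division, $T$ is onto at $x=0$. The new central cell is the sum of three parts:

- the span of $e^{\pm i\Psi}\mathbf e_1$, whose odd part is spanned by the new column;
- other formerly high modes, on which $\mathcal N$ is invertible by fact 2 of §6.2;
- the old central cell, which the old $T$ covers modulo the first two parts.

This proves the claim. Hence $T$ has a holomorphic right inverse of size $O(h^{-Q})$ on $h/2\le|x|\le3h$.

Choose $r\ge q+1$ larger than the jet orders needed in §6.5, and then choose $A\ge\max(A_0,6)$. Put $\gamma=h^{Q+1}$, and truncate all the series at a degree larger than $A(Q+1)$. Use a width between $\sigma'$ and $\sigma$.

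For small $h$, these polynomials satisfy the hypotheses of Proposition 6 on $I_h$. Let $X^+$ be the resulting smooth map. It differs from the polynomials by $O(h^{3Q+3})$ in $C^r$. So it satisfies (8) and (F1), and $Z^+$ is small.

Let $K_h$ be the set where $X^+$ satisfies (4) and
$$\big|\tilde\omega^+\cdot\ell^+-\tfrac12\big|\ge\gamma(1+|\ell^+|)^{-\nu}\qquad\text{for all }\ell^+\ne(0,-1). \tag{15}$$
The normal form of $X^+$ is $o(1)$-close in $C^{q+1}(I_h)$ to the extended one. Lemma 5(b), together with Lemma 4 used as in (v), gives
$$|I_h\setminus K_h|\le C\gamma^{1/q}=o(h).$$
Property (F2) holds on $K_h$ by Proposition 6.

It remains to prove (F3). Each quantity in (15) differs from its value at $b_0$ by $O(h|\ell^+|)$. For $|\ell^+|\le h^{-1/(\nu+2)}$, property (B1) therefore gives a polynomial lower bound. For larger $|\ell^+|$, (15) gives one, because $\gamma$ is a fixed power of $h$. Both bounds are uniform in $h$.

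Moreover, $s_1^+$ and $g_1^+$ converge to $s_1(b_0)$ and $g_1(b_0)$ in an analytic norm as $h\to0$. By dominated convergence, uniformly on $K_h$,
$$\kappa^+=\kappa(b_0)-\frac{|\mathsf s^+_{(0,-1)}|^2}{\tilde\omega^+_{d+1}+\frac12}+o(1).$$
By (B3) there are two cases.

- If $r_J(b_0)\ne0$, the denominator tends to $r_J(b_0)$ and the numerator tends to zero.
- If $r_J$ is flat at $b_0$, the denominator equals $\Theta_Jx^{2Q}(1+o(1))$ by (14), and so it is positive.

In both cases $\kappa^+\le\kappa(b_0)+o(1)<0$. This proves Proposition 7. ∎

## 7. Proof of Theorem 1

Fix $I_*$ and $m$. Start from the stationary family, with width $\sigma_0$. Use widths that decrease to $\sigma_0/2$, and choose every $J$ to be a multiple of $m$. All the resulting domains are then $m$-fold symmetric.

**Each new angle affects the patch.** Let $f\in C_c^\infty(\mathbb R^2)$. By (8),
$$\int_{D^+}f=\int_Df+(b-b_0)^Q\Big(2\pi\sum_k\Gamma_k\big\langle f(Z_k)\rho_k^{(1)}\big\rangle_\alpha+o(1)\Big).$$
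The first term on the right does not depend on $\psi$, and $\rho^{(1)}\ne0$. So for small $h$ the new family has the following property.

$(*)$ For some $f$ and some $\ell\in\mathbb Z^d$, the Fourier coefficient of $\int_{D^+}f$ at $(\ell,1)$ is nonzero throughout $I_h$.

**Almost every parameter survives.** For an integer $p\ge1$, a *$p$-successor* of a family is a family given by Proposition 7 that satisfies $(*)$ and changes $Z,\omega_1,\dots,\omega_d,c$ by less than $1/p$ at each point of its interval.

We claim that the compact sets of countably many $p$-successors cover $K$ up to a null set. Choose a countable collection whose union has maximal measure in $K$, and suppose the uncovered set has positive measure. Then it has a density point $b_0$ at which Proposition 7 applies. For small $h$, the set $K_h$ meets the uncovered set in positive measure. This contradicts maximality.

Repeat this construction for every $p$ and every family obtained. The result is a countable tree of families and a single exceptional null set.

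Fix $b$ outside that set. We can then successively choose exact solutions $(Z^d,\omega^d,c^d)$ of every dimension $d$, all with this same $b$. Each can be taken as close to its predecessor as we wish.

**The limit.** At stage $d$, record the following finitely many nonzero numbers:

- the Fourier coefficient in $(*)$, whose index $\ell^{(d)}\in\mathbb Z^d$ has last entry $1$;
- the numbers $\omega^d\cdot\ell$, for $\ell\in\mathbb Z^d$ with $0<|\ell|\le d$.

By (F1), each function $\omega^d\cdot\ell$ has only isolated zeros. So the second group is indeed nonzero after we add a countable set to the exceptional set.

Choose the increments to be summable, with sum less than $\delta$. Choose them also so small that each recorded number changes, over all later stages, by less than half its absolute value.

Then $Z^d$ converges in $\|\cdot\|^*_{\sigma_0/2}$ to a function $Z$ that is continuous on $\mathbb T^{\mathbb N}\times\mathbb T$. The speeds $c^d$ converge, and so does each frequency $\omega_i^d$. The limiting sequence $\omega$ is rationally independent. The areas are unchanged, so assertion 1 holds.

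The curves $Z_k^d(\varphi-\omega^dt,\alpha+c_k^dt)$ converge in $C^2_\alpha$, locally uniformly in $t$. We may therefore pass to the limit in the time-integrated contour dynamics equation. This proves assertion 2.

The map $\varphi\mapsto\mathbf 1_{D(\varphi)}$ is continuous. Suppose $D(\varphi)=D(\varphi+\theta)$. Yudovich's uniqueness theorem for bounded, compactly supported vorticity [15, Chapter 8] gives the same equality along the whole orbit of $\varphi$. This orbit is dense by Kronecker's theorem, so $D(\cdot+\theta)=D(\cdot)$.

The recorded Fourier coefficients are nonzero in the limit. Hence $e^{i\ell^{(d)}\cdot\theta}=1$ for every $d$. Since $\ell^{(d)}$ has last entry $1$, induction gives $\theta=0$. A continuous injection of a compact space into $L^1$ is an embedding, which proves assertion 3.

Each solution is a continuous function of a linear flow on a compact torus, so it is almost periodic. Its Bohr spectrum contains the infinitely many rationally independent numbers $\omega\cdot\ell^{(d)}$, so it is not quasi-periodic.

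For the annulus, exhaust $(0,1)$ by countably many intervals $I_*$, and take the union of the exceptional sets over these intervals and over $m$. For the disc, any surviving value of the dummy parameter gives the result. ∎

## References

1. Z. Hassainia, T. Hmidi, E. Roulley, *Invariant KAM tori around annular vortex patches for 2D Euler equations*, arXiv:2302.01311.
2. M. Berti, Z. Hassainia, N. Masmoudi, *Time quasi-periodic vortex patches of Euler equation in the plane*, Invent. Math. 233 (2023), 1279–1391.
3. Z. Hassainia, E. Roulley, *Boundary effects on the emergence of quasi-periodic solutions for Euler equations*, arXiv:2202.10053.
4. L. Franzoi, T. Hmidi, R. Montalto, *Time-periodic vortices near translating symmetric dipole patches*, arXiv:2607.07613.
5. J. Bernier, B. Grébert, T. Robert, *Infinite dimensional invariant tori for nonlinear Schrödinger equations*, arXiv:2412.11845.
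6. J. Bernier, M. Procesi, *Lagrangian invariant tori for completely resonant nonlinear Schrödinger equations*, arXiv:2610.26044.
7. Y. Wu, X. Yuan, *Infinite-dimensional invariant tori for the perturbed modified KdV equation*, arXiv:2611.24652.
8. G. Huang, *Infinite-dimensional invariant tori for generalized Benjamin–Ono equations on the circle*, arXiv:2612.03140.
9. L. Franzoi, R. Montalto, *Time almost-periodic solutions of the incompressible Euler equations*, arXiv:2312.10514.
10. R. de la Llave, A. González, À. Jorba, J. Villanueva, *KAM theory without action-angle variables*, Nonlinearity 18 (2005).
11. M. Berti, L. Franzoi, A. Maspero, *Traveling quasi-periodic water waves with constant vorticity*, Arch. Ration. Mech. Anal. 240 (2021).
12. J. Pöschel, *On the construction of almost periodic solutions for a nonlinear Schrödinger equation*, Ergodic Theory Dynam. Systems 22 (2002).
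13. L. H. Eliasson, *Floquet solutions for the 1-dimensional quasi-periodic Schrödinger equation*, Comm. Math. Phys. 146 (1992).
14. J. Biello, J. K. Hunter, *Nonlinear Hamiltonian waves with constant frequency and surface waves on vorticity discontinuities*, Comm. Pure Appl. Math. 63 (2010).
15. A. Majda, A. Bertozzi, *Vorticity and Incompressible Flow*, Cambridge University Press, 2002.
16. H. Rüssmann, *Invariant tori in non-degenerate nearly integrable Hamiltonian systems*, Regul. Chaotic Dyn. 6 (2001), 119–204.
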